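\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\lw}{lw}
\DeclareMathOperator{\wid}{width}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Makai's conjecture and symplectic balls]{Makai's conjecture and symplectic balls in Lagrangian products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Makai's conjecture from 1978: every convex body $K\subset\R^n$ satisfies $\vol(K)\vol((K-K)^\circ)\geq (n+1)/n!$, with equality exactly for simplices. This gives the sharp lower bound for the volume of a convex body of given lattice width and proves the conjecture of \'Alvarez Paiva, Balacheff, and Tzanev on unavoidable bodies. Our starting point is Rudolf's theorem that the Lagrangian product of a diamond and a square is a symplectic ball wherever the diagonals of the diamond cross. We extend the underlying ball embedding to arbitrary families of concurrent chords in every dimension. As further consequences, all normalized symplectic capacities agree up to a factor less than $2$ on Lagrangian products with one centrally symmetric factor, and the Gromov width of a toric manifold exceeds half the lattice width of its moment polytope.
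\end{abstract}

\maketitle

\section{Introduction and main results}

Makai's conjecture is a volume product inequality for convex bodies which need not be symmetric. It was raised in \cite{Makai} in the study of non-separable lattice arrangements. It states that every convex body $K\subset\R^n$, i.e., every compact convex set with nonempty interior, satisfies
\begin{equation}\label{eq:makai}
\vol(K)\vol\left((K-K)^\circ\right)\geq\frac{n+1}{n!},
\end{equation}
where $K-K$ is the difference body and $^\circ$ denotes polarity. This is a covering problem: if lengths are measured by the support function $h_T$ of a convex body $T=-T$, and $K$ covers a translate of every segment of length $1$, then $\vol(K\times T)$ should be at least $(n+1)/n!$. By Minkowski's lattice point theorem, \eqref{eq:makai} implies the lattice version of the conjecture,
\begin{equation}\label{eq:makailattice}
\vol(K)\geq\frac{n+1}{2^n\,n!}\,\lw(K)^n,\qquad \lw(K):=\min_{m\in\Z^n\setminus\{0\}}h_{K-K}(m).
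\end{equation}
The number $\lw(K)$ is the lattice width of $K$.

We begin with an account of what is known.

For $n=2$, inequality \eqref{eq:makai} is due to Eggleston \cite{Eggleston}, and \eqref{eq:makailattice} to Fejes T\'oth and Makai \cite{FTM}. \'Alvarez Paiva, Balacheff, and Tzanev \cite{ABT} came to the same circle of questions from systolic geometry. They conjectured that a convex body which meets every hyperplane $\langle m,x\rangle=1$, $m\in\Z^n\setminus\{0\}$, has volume at least $(n+1)/n!$, and they proved this in the plane. A refinement of \eqref{eq:makailattice} by successive minima was conjectured by Makai and Martini \cite{MM} and proven in the plane by Henk and Xue \cite{HX}. We know of no proof of these statements for $n\geq3$. Kuperberg's bound for the Mahler volume \cite{Kuperberg} and the difference body inequality \cite{RS57} give \eqref{eq:makai} up to an exponential factor. The symmetric Mahler conjecture, proven in the recent preprint \cite{OpenAI}, reduces the loss in this argument to a factor of order $\sqrt n$.

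Volume products are tied to symplectic geometry by Viterbo's volume--capacity inequality for Lagrangian products $K\times T$, see \cite{AKO}. This inequality fails in general \cite{HKO}. It holds if one factor is a simplex or a parallelotope \cite{Balitskiy}, a trapezoid \cite{Rudolf}, or any quadrilateral \cite{BMP}. If both factors are centrally symmetric, it follows from the main result of \cite{OpenAI}, which says that $K\times K^\circ$ has Gromov width $4$ when $K=-K$. An asymptotic version of the problem asks whether all normalized capacities of convex bodies agree up to a factor independent of the dimension, see \cite{GO}.

The idea which we take up comes from Rudolf's paper \cite{Rudolf}. There, volume bounds for $K\times T$ are treated as problems of covering translates of short billiard trajectories, and most of the optimal covers are shown to give symplectic balls. For a square, the trajectories are two segments, and the optimal covers are the diamonds having these segments as diagonals. By \cite[Theorem 3.1]{Rudolf}, the interior of the product is a ball \emph{wherever the two diagonals cross}. Related embeddings appear in \cite{Schlenk,LMS,MP}. We show that this freedom persists for any number of segments in any dimension.

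Let us fix the setting. We equip $\R^{2n}=\R^n(x)\times\R^n(y)$ with the form $\sum dx_i\wedge dy_i$. We write $B^{2n}(a)$ for the open ball of radius $\sqrt{a/\pi}$, which has volume $a^n/n!$. The Gromov width $w_G(X)$ is the supremum of all $a$ for which $B^{2n}(a)$ embeds symplectically into the interior of $X$. A \emph{normalized capacity} $c$ is monotone under symplectic embeddings, is $2$-homogeneous under dilations, and takes the value $a$ on $B^{2n}(a)$ and on $B^2(a)\times\R^{2n-2}$. In particular, $w_G\leq c$.

Our first main result settles Makai's conjecture together with its equality case.

\begin{theorem}\label{Thm:makai}
Every convex body $K\subset\R^n$ satisfies \eqref{eq:makai}. Equality holds if and only if $K$ is a simplex.
\end{theorem}

We derive it from our second main result, which computes all normalized capacities of a family of Lagrangian products. For a convex body $K$ and a point $o\in K$, possibly on the boundary, we define the \emph{chord body}
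\[
D_oK:=\conv\{a-a' : a,a'\in K,\ o\in[a,a']\}.
\]
This is an origin-symmetric convex body with $K-o\subseteq D_oK\subseteq K-K$.

\begin{theorem}\label{Thm:chord}
Let $K\subset\R^n$ be any convex body and $o$ any point of $K$. Then
\[
c\left(K\times(D_oK)^\circ\right)=2
\]
for every normalized capacity $c$. In particular,
\begin{equation}\label{eq:chordvolume}
\vol(K)\vol\left((D_oK)^\circ\right)\geq\frac{2^n}{n!}.
\end{equation}
\end{theorem}

If $K=-K$ and $o=0$, then $D_oK=2K$, and Theorem \ref{Thm:chord} is the theorem of \cite{OpenAI}. If $K$ is a pyramid with apex $o$, then \eqref{eq:chordvolume} is Makai's inequality for the base.

Taking for $o$ the centroid leads to our third main result. For $T=-T$, let
\[
\wid_T(K):=\max\{t>0: tT^\circ\subseteq K-K\}
\]
be the minimal width of $K$ in the norm $h_T$.

\begin{theorem}\label{Thm:width}
Let $K,T\subset\R^n$ be convex bodies with $T=-T$. Then every normalized capacity $c$ satisfies
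\[
\left(1+\frac1n\right)\wid_T(K)\leq c(K\times T)\leq 2\wid_T(K).
\]
For $c=w_G$, both constants are attained in every dimension.
\end{theorem}

So the asymptotic question has a positive answer for all convex billiard tables in all normed spaces, the Euclidean ones included. For the Ekeland--Hofer--Zehnder capacity $c_{EHZ}$, the lower bound is due to Akopyan, Karasev, and Petrov \cite{AKP}. For the Gromov width, applying \cite{OpenAI} to a homothet of $T^\circ$ inside $K$ gives only the constant $4/(n+1)$. We do not decide whether Viterbo's inequality holds for all products in Theorem \ref{Thm:width}.

Theorems \ref{Thm:makai} and \ref{Thm:width} have the following consequences. Let $\lambda_1\leq\dots\leq\lambda_n$ be the successive minima of $(K-K)^\circ$ with respect to $\Z^n$, so that $\lambda_1=\lw(K)$.

\begin{corollary}\label{Cor:lattice}
Let $K\subset\R^n$ be any convex body.
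\begin{itemize}
\item[(i)] We have $\vol(K)\geq\frac{n+1}{2^nn!}\,\lambda_1\cdots\lambda_n$. In particular, \eqref{eq:makailattice} holds.
\item[(ii)] If $K$ meets every hyperplane $\langle m,x\rangle=1$ with $m\in\Z^n\setminus\{0\}$, then $\vol(K)\geq\frac{n+1}{n!}$.
\item[(iii)] We have $w_G\left(K\times\R^n/\Z^n\right)\geq\frac{n+1}{2n}\lw(K)$.
\end{itemize}
The bounds in \emph{(i)} and \emph{(ii)} are sharp, and only simplices attain them. In \emph{(iii)}, the best constant independent of $n$ is $\frac12$.
\end{corollary}

A closed symplectic toric manifold with moment polytope $K$ contains $\interior K\times\R^n/\Z^n$, so (iii) bounds its Gromov width from below. A bound of this form, with a constant tending to $0$ as $n\to\infty$, was derived from the flatness theorem by Averkov, Hofscheier, and Nill \cite{AHN}.

The analytic scheme of our embedding is that of \cite{OpenAI}, where all chords are bisected by $o$. One attaches a conformal map to each slab, takes high powers, obtains a ball from their order of vanishing, and integrates in the imaginary direction. The symmetric planar domain needed for this goes back to Gross \cite{Gross}. What we add is a family of asymmetric domains which realize Rudolf's sliding of the diagonals, the estimate for these domains, and the chord body with its applications. We prove all steps of the embedding and use no result of \cite{OpenAI}. After passing to the pyramid, one can also obtain \eqref{eq:makai} from the symmetric Mahler inequality in dimension $n+1$ and Theorem \ref{Thm:RS} below. We use this second route for the equality case. It does not give Theorems \ref{Thm:chord} and \ref{Thm:width}.

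The paper is organized as follows. Section \ref{Sec:prelim} collects preliminaries, and Section \ref{Sec:embedding} constructs the ball embeddings. We then treat three choices of the point $o$: an arbitrary point (Section \ref{Sec:general}), the apex of a pyramid (Section \ref{Sec:pyramid}), and the centroid (Section \ref{Sec:centroid}). These give Theorems \ref{Thm:chord}, \ref{Thm:makai}, and \ref{Thm:width}, respectively. Corollary \ref{Cor:lattice} is proven in Section \ref{Sec:corollary}.

\section{Preliminaries}\label{Sec:prelim}

Translations and the maps $\phi\times(\phi^T)^{-1}$, $\phi\in GL_n(\R)$, are symplectomorphisms. Hence every normalized capacity satisfies
\begin{equation}\label{eq:scaling}
c(\lambda K\times\mu T)=\lambda\mu\,c(K\times T),\qquad\lambda,\mu>0.
\end{equation}

The next two theorems are needed only for the equality and sharpness statements. The first is the Minkowski billiard characterization of the normalized capacity $c_{EHZ}$.

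\begin{theorem}[\cite{AO,ABKS,RudolfBilliard}]\label{Thm:billiard}
For convex bodies $K,T\subset\R^n$, the number $c_{EHZ}(K\times T)$ is the minimum of $\sum_j h_T(q_{j+1}-q_j)$ over all closed polygonal curves with at most $n+1$ vertices $q_j$ which cannot be translated into $\interior K$.
\end{theorem}

\begin{theorem}[Rogers and Shephard \cite{RS58}]\label{Thm:RS}
If a convex body $P\subset\R^d$ contains the origin, then $\vol(\conv(P\cup-P))\leq2^d\vol(P)$. If equality holds, then $P$ is a simplex.
\end{theorem}

Our upper bounds come from the following standard observation.

\begin{proposition}\label{Prop:upper}
Let $K,T\subset\R^n$ be convex bodies with $T=-T$, and let $v\in\partial(K-K)$. Then $c(K\times T)\leq2h_T(v)$ for every normalized capacity $c$.
\end{proposition}

\begin{proof}
Choose an outer normal $u$ of $K-K$ at $v$ with $\langle u,v\rangle=h_{K-K}(u)=1$. There is a map $\phi\times(\phi^T)^{-1}$ whose first pair of conjugate coordinates is $(\langle u,x\rangle,\langle v,y\rangle)$. On $K\times T$, this pair takes values in a rectangle with sides $1$ and $2h_T(v)$. The rectangle embeds symplectically into every disc of larger area.
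\end{proof}

\section{Symplectic embeddings of the Euclidean ball}\label{Sec:embedding}

Let $b_1,\dots,b_m$ be nonzero vectors which span $\R^n$, and let $\alpha_1,\dots,\alpha_m\in[0,1]$. We define the convex bodies
\[
\diamondsuit:=\conv\bigcup_{j=1}^m\left[-(1-\alpha_j)b_j,\alpha_jb_j\right],\qquad
\square:=\{y:|\langle b_j,y\rangle|\leq1\text{ for all }j\}.
\]
For the standard basis of $\R^2$, these are the diamond and the square of \cite{Rudolf}, up to translation and scaling.

\begin{theorem}\label{Thm:embedding}
We have $w_G(\diamondsuit\times\square)\geq2$.
\end{theorem}

We first introduce the planar domain which belongs to a single segment. Fix $\alpha\in(0,1)$ and put
\[
\beta=1-\alpha,\qquad\sigma=e^{2\pi i\alpha},\qquad\kappa=\frac1{\pi^2\alpha\beta}.
\]
On the open unit disc $\D$, we define
\[
F(\zeta)=\kappa\sum_{l=1}^\infty\frac{1-\bar\sigma^l}{l^2}\,\zeta^l,\qquad
H(\zeta)=\zeta F'(\zeta)=\kappa\log\frac{1-\bar\sigma\zeta}{1-\zeta}.
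\]
Points of the image of $F$ are written as $\xi+i\eta$. The proof rests on three lemmata.

\begin{lemma}\label{Lem:lens}
The map $F$ is a biholomorphism of $\D$ onto a bounded convex domain $L\subset\{|\xi|<1\}$. Let $g:L\to\D$ be its inverse. Then the function $\im H\circ g$ has positive $\eta$-derivative, and it has exactly one zero on each vertical chord of $L$.
\end{lemma}

\begin{lemma}\label{Lem:primitive}
There are smooth functions $P_k:L\to\R$, $k\geq1$, and numbers $\eps_k\to0$ such that
\[
\partial_\eta P_k=\frac2{\pi k}\left|(g^k)'\right|^2
\quad\text{and}\quad
-\beta|g|^{2k}-\eps_k\leq P_k\leq\alpha|g|^{2k}+\eps_k\quad\text{on }L.
\]
\end{lemma}

For a smooth real function $\varphi$ on an open subset of $\C^n$, we write $\omega_\varphi=\frac i2\partial\bar\partial\varphi$. Thus $\omega_{|z|^2}$ is the standard form.

\begin{lemma}\label{Lem:ball}
Let $\Omega\subset\C^n$ be an open neighbourhood of $0$, and let $\tau=\sum_{j=1}^m|f_j|^2$ with $f_j$ holomorphic on $\Omega$. Suppose that $\tau$ vanishes only at $0$, that $\log\tau=k\log|z|^2+O(1)$ near $0$, and that $\{\tau\leq t\}$ is compact for all $t<1$. Then $B^{2n}(a)$ embeds symplectically into $\left(\{\tau<1\},\omega_{\tau+|z|^2}\right)$ for every $0<a<\pi k$.
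\end{lemma}

We prove the lemmata in this order and then combine them.

\begin{proof}[Proof of Lemma \ref{Lem:lens}]
For $0<\theta<2\pi$, we have $\arg(1-e^{i\theta})=(\theta-\pi)/2$. This gives
\begin{equation}\label{eq:boundary}
\im H(e^{i\theta})=
\begin{cases}
1/(\pi\alpha),&0<\theta<2\pi\alpha,\\
-1/(\pi\beta),&2\pi\alpha<\theta<2\pi.
\end{cases}
\end{equation}
The M\"obius map $(1-\bar\sigma\zeta)/(1-\zeta)$ sends $\D$ onto a half-plane with $0$ on its boundary. So $H$ maps $\D$ biholomorphically onto the horizontal strip between the two heights in \eqref{eq:boundary}, and $H(0)=0$. In particular, $H$ is starlike, and therefore
\[
\re\frac{\zeta H'(\zeta)}{H(\zeta)}>0\quad\text{on }\D,
\]
where the quotient is $1$ at $\zeta=0$. By Alexander's theorem, $F$ is univalent with convex image. For both facts, see \cite[Section 2.5]{Duren}.

The series for $F$ converges uniformly on $\overline\D$, so $L$ is bounded. Away from $1$ and $\sigma$, we have $\frac d{d\theta}\re F(e^{i\theta})=-\im H(e^{i\theta})$. Hence $\re F(e^{i\theta})$ decreases linearly by $2$ on the first arc in \eqref{eq:boundary} and increases linearly by $2$ on the second. Its mean is $\re F(0)=0$. It follows that $\re F(1)=1$ and $\re F(\sigma)=-1$, and the maximum principle gives $|\re F|<1$ on $\D$.

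For $\zeta=g(\xi+i\eta)$, we have $\partial_\eta\zeta=i/F'(\zeta)=i\zeta/H(\zeta)$. Thus
\begin{equation}\label{eq:derivatives}
\partial_\eta\im H=\re\frac{\zeta H'}H>0,
\qquad
\partial_\eta\log|\zeta|=\frac{\im H}{|H|^2}\quad(\zeta\neq0).
\end{equation}
At an end of a vertical chord of $L$, the point $\zeta$ can accumulate only on $\partial\D\setminus\{1,\sigma\}$, because $|\xi|<1$. So at each end, $\im H$ tends to one of the two values in \eqref{eq:boundary}. Being strictly increasing, it runs from the negative value to the positive one.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Lem:primitive}]
Let $\xi+i\eta_0(\xi)$ be the zero from Lemma \ref{Lem:lens}. By the implicit function theorem, $\eta_0$ is smooth. We write $\zeta=g(\xi+i\eta)$ and $r=|\zeta|$, and we set
\[
W_k=\frac1k\left|(g^k)'\right|^2=\frac{kr^{2k-2}}{|F'(\zeta)|^2},
\qquad
P_k(\xi+i\eta)=\frac2\pi\int_{\eta_0(\xi)}^\eta W_k(\xi+is)\,ds.
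\]
Then $P_k$ is smooth and has the required derivative. For $\zeta\neq0$, we have $W_k=kr^{2k}/|H|^2$.

Fix $\delta\in(0,1)$, and consider
\[
\Sigma=\left\{\zeta\in\D:-\frac{1-\delta}{\pi\beta}\leq\im H(\zeta)\leq\frac{1-\delta}{\pi\alpha}\right\},
\qquad
G=(1-r)\re\left(\zeta H'\overline H\right).
\]
We claim that
\begin{equation}\label{eq:G}
G(\zeta)\to+\infty\quad\text{as }r\to1\text{ within }\Sigma.
\end{equation}
The M\"obius map from the previous proof sends $\Sigma$ onto a sector whose two sides lie strictly inside the half-plane. Hence $\Sigma$ lies between two circular arcs from $1$ to $\sigma$ which meet $\partial\D$ transversally. So $\Sigma$ approaches $\partial\D$ only at the points $\zeta_0\in\{1,\sigma\}$, and near each of them we have $|\zeta_0-\zeta|\leq C(1-r)$ on $\Sigma$ for some $C=C(\alpha,\delta)$. The function
\[
q:=(1-r)\zeta H'=\kappa\left(\frac{1-r}{1-\zeta}-\frac{1-r}{1-\bar\sigma\zeta}\right)
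\]
satisfies $|q|\leq2\kappa$, and near $\zeta_0$ in $\Sigma$ we have
\[
\re\frac{1-r}{1-\bar\zeta_0\zeta}\geq\frac{(1-r)^2}{|\zeta_0-\zeta|^2}\geq\frac1{C^2}.
\]
As $\zeta\to1$ in $\Sigma$, we therefore have $\liminf\re q>0$ and $\re H\to+\infty$. As $\zeta\to\sigma$ in $\Sigma$, we have $\limsup\re q<0$ and $\re H\to-\infty$. Since $G=\re q\,\re H+\im q\,\im H$ and the last product is bounded, \eqref{eq:G} follows.

Choose $r_0\in(0,1)$ such that $G\geq1/\delta$ on $\Sigma\cap\{r>r_0\}$. Let $\xi+i\eta\in L$ with $\eta\geq\eta_0(\xi)$. By \eqref{eq:derivatives}, both $\im H$ and $r$ increase along the path of integration, and $\im H\geq0$ there. We divide the path into three parts.

On the part where $r\leq r_0$, we have $W_k\leq kr_0^{2k-2}/\min_{|\zeta|\leq r_0}|F'|^2$. Since $L$ is bounded, the integral of $W_k$ over this part tends to $0$ as $k\to\infty$, uniformly in $\xi$ and $\eta$.

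On the part where $r>r_0$ and $\zeta\in\Sigma$, we use \eqref{eq:derivatives} and $k(1-r)r^{2k}\leq1$ to get
\[
W_k=\frac{k(1-r)r^{2k}}G\,\partial_\eta\im H\leq\delta\,\partial_\eta\im H.
\]
The strip $H(\D)$ has height $\pi\kappa$, so the integral over this part is at most $\pi\kappa\delta$.

On the remaining part, we have $\im H>(1-\delta)/(\pi\alpha)$, and \eqref{eq:derivatives} gives
\[
W_k=\frac{\partial_\eta(r^{2k})}{2\im H}\leq\frac{\pi\alpha}{2(1-\delta)}\,\partial_\eta(r^{2k}).
\]
The integral over this part is at most $\frac{\pi\alpha}{2(1-\delta)}|g(\xi+i\eta)|^{2k}$.

Adding the three bounds, we find
\[
0\leq P_k\leq\alpha|g|^{2k}+\frac\delta{1-\delta}+2\kappa\delta+o(1)\qquad\text{for }\eta\geq\eta_0(\xi),
\]
where the term $o(1)$ is uniform on $L$. Below $\eta_0(\xi)$, we have $\im H\leq0$, and $r$ increases downwards. The same three estimates, with $\beta$ in place of $\alpha$, then bound $-P_k$. Since $\delta$ was arbitrary, the lemma follows.
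\end{proof}

\begin{proof}[Proof of Lemma \ref{Lem:ball}]
Put $U=\{\tau<1\}$, and choose numbers $t<1$ and $\nu$ with $a/\pi<\nu<tk$. Let $\chi:\R\to\R$ be smooth, convex, and increasing, with $\chi'=t$ near $-\infty$ and $\chi(s)=e^s$ on $[s_0,\infty)$ for some $s_0<0$. Since $\log\tau$ is plurisubharmonic, so is the smooth function $\varphi=\chi(\log\tau)$ on $U\setminus\{0\}$. It equals $\tau$ outside a compact subset of $U$, and $\varphi=tk\log|z|^2+O(1)$ near $0$.

Fix a ball $\{|z|\leq R\}\subset U$. For $\delta\in(0,1]$, consider the plurisubharmonic function
\[
\psi_\delta=\nu\log(|z|^2+\delta)-C.
\]
We choose $C$ so large that $\psi_\delta<\varphi-1$ near $\{|z|=R\}$ for all such $\delta$. Since $\nu<tk$, there is a $\rho\in(0,R)$, independent of $\delta$, such that $\psi_\delta>\varphi+1$ for $0<|z|\leq\rho$.

Let $M:\R\to\R$ be smooth and convex, with $M(s)=0$ for $s\leq-1$ and $M(s)=s$ for $s\geq1$. The function $(s,s')\mapsto s+M(s'-s)$ is convex and nondecreasing in both variables. Therefore
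\[
\widetilde\tau:=
\begin{cases}
\psi_\delta,&|z|\leq\rho,\\
\varphi+M(\psi_\delta-\varphi),&\rho\leq|z|\leq R,\\
\varphi,&|z|\geq R,
\end{cases}
\]
is smooth and plurisubharmonic on $U$, and $\widetilde\tau-\tau$ has compact support. All convex combinations of $\omega_{\tau+|z|^2}$ and $\omega_{\widetilde\tau+|z|^2}$ are K\"ahler forms, and the difference of these two forms has a compactly supported primitive. By Moser's argument, the two forms on $U$ are symplectomorphic.

On $\{|z|<\rho\}$, we have $\widetilde\tau+|z|^2=f(|z|^2)$ with $f(s)=\nu\log(s+\delta)+s-C$. The function $sf'(s)$ has positive derivative. So $z\mapsto\sqrt{f'(|z|^2)}\,z$ is a diffeomorphism of $\{|z|<\rho\}$ onto $B^{2n}(\pi\rho^2f'(\rho^2))$. If $\lambda_0$ is the radial primitive of the standard form, this map pulls $d\lambda_0$ back to $d(f'(|z|^2)\lambda_0)=\omega_{f(|z|^2)}$. Finally,
\[
\pi\rho^2f'(\rho^2)>\frac{\pi\nu\rho^2}{\rho^2+\delta}>a
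\]
for small $\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:embedding}]
Suppose first that all $\alpha_j$ lie in $(0,1)$. We show that
\begin{equation}\label{eq:goal}
w_G(N\times\square)\geq2\quad\text{for every open neighbourhood $N$ of }\diamondsuit.
\end{equation}
Let $L_j$, $g_j$, and $P_{j,k}$ be given by Lemmata \ref{Lem:lens} and \ref{Lem:primitive} for $\alpha=\alpha_j$. For $z=u+iv\in\C^n$, we put $\xi_j=\langle b_j,u\rangle$, $\eta_j=\langle b_j,v\rangle$, and $\ell_j=\xi_j+i\eta_j$. We define
\[
\Omega=\{z:\ell_j(z)\in L_j\text{ for all }j\},
\qquad
\tau=\sum_{j=1}^m|g_j(\ell_j)|^{2k}.
\]
The set $\Omega$ is open, convex, and independent of $k$. It is bounded because the $b_j$ span $\R^n$. For the same reason, $\tau$ vanishes only at $0$ and is comparable to $|z|^{2k}$ near $0$. The condition $\tau\leq t<1$ confines each $\ell_j$ to a compact subset of $L_j$. So Lemma \ref{Lem:ball} applies.

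Define $\Phi=(x,y):\Omega\to\R^{2n}$ by
\[
x=\frac2{\pi k}\,v+\sum_{j=1}^mP_{j,k}(\ell_j)\,b_j,\qquad y=-u.
\]
By Lemma \ref{Lem:primitive},
\begin{align*}
\Phi^*\sum_i dx_i\wedge dy_i
&=\frac2{\pi k}\sum_i du_i\wedge dv_i+\sum_jd\xi_j\wedge d\left(P_{j,k}(\ell_j)\right)\\
&=\frac2{\pi k}\Big(\sum_i du_i\wedge dv_i+\sum_j\left|(g_j^k)'(\ell_j)\right|^2d\xi_j\wedge d\eta_j\Big)
=\frac2{\pi k}\,\omega_{\tau+|z|^2}.
\end{align*}
For fixed $u$, the map $v\mapsto x$ is defined on a convex set and has the positive definite derivative
\[
\frac2{\pi k}\Big(I+\sum_j\left|(g_j^k)'(\ell_j)\right|^2b_jb_j^T\Big).
\]
Hence $\Phi$ is injective, and it is a symplectic embedding of $(\Omega,\frac2{\pi k}\omega_{\tau+|z|^2})$. By Lemma \ref{Lem:ball}, the open set $\Phi(\{\tau<1\})$ has Gromov width at least $2$.

It remains to locate this set. We have $y\in\interior\square$, because $|\xi_j|<1$ for all $j$. By Lemma \ref{Lem:primitive}, at each point of $\Omega$ we can write
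\[
P_{j,k}(\ell_j)=|g_j(\ell_j)|^{2k}t_j+e_j,\qquad t_j\in[-(1-\alpha_j),\alpha_j],
\]
where $e_j\to0$ uniformly as $k\to\infty$. Thus $x$ differs from $\sum_j|g_j(\ell_j)|^{2k}t_jb_j$ by an error which tends to $0$ uniformly. If $\tau<1$, this sum is a convex combination of $0$ and the points $t_jb_j$, so it lies in $\diamondsuit$. For large $k$, we obtain \eqref{eq:goal}.

For general $\alpha_j\in[0,1]$, a given neighbourhood $N$ still contains $\diamondsuit$ after a small change of the $\alpha_j$. So \eqref{eq:goal} holds in this case as well. Now take for $N$ the interior of the dilate of $\diamondsuit$ by a factor $\lambda>1$ about an interior point. By \eqref{eq:scaling}, we get $\lambda\,w_G(\diamondsuit\times\square)\geq2$, and we let $\lambda\to1$.
\end{proof}

\section{The general case}\label{Sec:general}

\begin{proof}[Proof of Theorem \ref{Thm:chord}]
We may assume $o=0$. Let $\lambda>1$. There are finitely many nondegenerate segments $[a_j',a_j]\subseteq K$ containing $0$ such that the vectors $b_j=a_j-a_j'$ satisfy
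\[
D_0K\subseteq\lambda\conv\{\pm b_1,\dots,\pm b_m\}.
\]
These segments have the form $[-(1-\alpha_j)b_j,\alpha_jb_j]$ with $\alpha_j\in[0,1]$. The associated bodies from Section \ref{Sec:embedding} satisfy $\diamondsuit\subseteq K$ and $\square\subseteq\lambda(D_0K)^\circ$. Applying Theorem \ref{Thm:embedding} and \eqref{eq:scaling} and letting $\lambda\to1$, we get
\[
w_G\left(K\times(D_0K)^\circ\right)\geq2.
\]
Symplectic embeddings preserve volume, so this already proves \eqref{eq:chordvolume}.

For the upper bound, let $s\geq0$ be maximal with $-sK\subseteq K$. There is a vector $u\neq0$ with $h_K(-u)=s\,h_K(u)$. Indeed, if $0\in\interior K$, then $s$ is the minimum of $h_K(-u)/h_K(u)$ on the unit sphere. If $0\in\partial K$, then $s=0$, and we take for $-u$ an outer normal at $0$.

Choose $a\in K$ with $\langle u,a\rangle=h_K(u)$. The segment $[-sa,a]$ lies in $K$ and contains $0$, so $v=(1+s)a$ belongs to $D_0K$. Moreover,
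\[
\langle u,v\rangle=h_K(u)+h_K(-u)=h_{K-K}(u),
\]
so $v\in\partial(K-K)$. Since $h_{(D_0K)^\circ}(v)\leq1$, Proposition \ref{Prop:upper} gives $c(K\times(D_0K)^\circ)\leq2$.
\end{proof}

\section{The pyramid-case}\label{Sec:pyramid}

For a convex body $K\subset\R^n$, we consider in $\R^{n+1}$ the bodies
\[
P=\conv\left(\{0\}\cup(K\times\{1\})\right),\qquad C=\conv(P\cup-P).
\]
The apex $0$ is an extreme point of $P$, so every segment in $P$ which contains it ends there. Hence $D_0P=C$.

\begin{lemma}\label{Lem:pyramid}
We have
\[
\vol(P)\vol(C^\circ)=\frac{2^{n+1}}{(n+1)^2}\vol(K)\vol\left((K-K)^\circ\right).
\]
\end{lemma}

\begin{proof}
A point $(y,t)$ lies in $C^\circ$ if and only if $|\langle x,y\rangle+t|\leq1$ for all $x\in K$, i.e., if and only if
\[
-1+h_K(-y)\leq t\leq1-h_K(y).
\]
Therefore
\begin{align*}
\vol(C^\circ)&=\int_{\R^n}\max\{0,2-h_{K-K}(y)\}\,dy\\
&=\int_0^2\vol\left(s(K-K)^\circ\right)ds=\frac{2^{n+1}}{n+1}\vol\left((K-K)^\circ\right).
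\end{align*}
It remains to note that $\vol(P)=\vol(K)/(n+1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:makai}]
Theorem \ref{Thm:chord} in dimension $n+1$ gives
\begin{equation}\label{eq:pyramid}
\vol(P)\vol(C^\circ)\geq\frac{2^{n+1}}{(n+1)!}.
\end{equation}
By Lemma \ref{Lem:pyramid}, this is the same inequality as \eqref{eq:makai}.

If $K$ is a simplex, then a linear map takes $P$ to $\conv\{0,e_1,\dots,e_{n+1}\}$, and its inverse transpose takes $C^\circ$ to $[-1,1]^{n+1}$. So equality holds in \eqref{eq:pyramid}.

Conversely, suppose that equality holds in \eqref{eq:pyramid}. We apply Theorem \ref{Thm:chord} to the symmetric body $C$ and its centre. Since $D_0C=2C$, we get
\[
\vol(C)\vol(C^\circ)\geq\frac{4^{n+1}}{(n+1)!}=2^{n+1}\vol(P)\vol(C^\circ).
\]
So $P$ is an equality case of Theorem \ref{Thm:RS}, and hence a simplex. Its facet $K\times\{1\}$ is then a simplex as well.
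\end{proof}

\section{The centroid-case}\label{Sec:centroid}

\begin{proof}[Proof of Theorem \ref{Thm:width}]
Put $w=\wid_T(K)$. The body $wT^\circ$ touches $\partial(K-K)$ at a point $v$ with $h_T(v)=w$. So the upper bound follows from Proposition \ref{Prop:upper}.

For the lower bound, we place the centroid of $K$ at the origin. Then $-\frac1nK\subseteq K$ by a classical theorem of Minkowski, see \cite{Schneider}. For each $a\in K$, the segment $[-\frac1na,a]$ therefore lies in $K$. It follows that
\[
D_0K\supseteq\frac{n+1}n\conv(K\cup-K)\supseteq\frac{n+1}{2n}(K-K)\supseteq\frac{n+1}{2n}\,wT^\circ.
\]
Passing to polars gives $T\supseteq\frac{n+1}{2n}w(D_0K)^\circ$. By Theorem \ref{Thm:chord} and \eqref{eq:scaling},
\[
c(K\times T)\geq w_G(K\times T)\geq\frac{n+1}n\,w.
\]

To see that the constants are attained, we take $T=(K-K)^\circ$, so that $w=1$. If $K=-K$, then $T=(D_0K)^\circ$ and $w_G(K\times T)=2$.

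Now let $K$ be a simplex with vertices $v_0,\dots,v_n$ and centroid $0$. Consider the closed polygonal curve with vertices $q_j=-v_j/n$, as in \cite[Lemma 4.2]{Rudolf} for $n=2$. The point $q_j$ lies on the facet opposite to $v_j$. No translation increases all barycentric coordinates, so the curve cannot be translated into $\interior K$. Each of its $n+1$ edge vectors lies in $\frac1n(K-K)=\frac1nT^\circ$. Theorem \ref{Thm:billiard} gives
\[
w_G(K\times T)\leq c_{EHZ}(K\times T)\leq\frac{n+1}n.\qedhere
\]
\end{proof}

\section{Proof of Corollary \ref{Cor:lattice}}\label{Sec:corollary}

\underline{Ad (i)}: Minkowski's second theorem, see \cite{Gruber}, gives
\[
\lambda_1\cdots\lambda_n\vol\left((K-K)^\circ\right)\leq2^n.
\]
Together with Theorem \ref{Thm:makai}, this proves the bound and shows that equality forces $K$ to be a simplex.

\underline{Ad (ii)}: The hypothesis implies $h_K(\pm m)\geq1$ for all $m\in\Z^n\setminus\{0\}$. Hence $\lambda_1\geq2$, and (i) applies.

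\underline{Ad (iii)}: Let $T=\frac12\lw(K)(K-K)^\circ$. Any two points $y,y'\in\interior T$ satisfy $h_{K-K}(y-y')<\lw(K)$, so their difference is not a nonzero lattice vector. Hence $\interior K\times\interior T$ embeds symplectically into $\interior K\times\R^n/\Z^n$. Since $\wid_T(K)=\frac12\lw(K)$, the bound follows from Theorem \ref{Thm:width}.

For the sharpness statements, consider the simplex
\[
S=\conv\{e_1,\dots,e_n,-e_1-\dots-e_n\},
\]
which has volume $(n+1)/n!$. Its vertices are lattice points and $0$ is an interior point, so $h_S(m)\geq1$ for all $m\in\Z^n\setminus\{0\}$. Thus $S$ satisfies the hypothesis of (ii). Its width in each coordinate direction is $2$, so $\lambda_1=\dots=\lambda_n=2$. This gives equality in (i) and (ii). Finally, a comparison of volumes yields
\[
w_G\left(S\times\R^n/\Z^n\right)\leq(n+1)^{1/n}=\frac{(n+1)^{1/n}}2\lw(S).
\]
Hence no constant larger than $\frac12$ is admissible in (iii) for all $n$.\qed

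\begin{thebibliography}{99}

\bibitem{ABKS} A. Akopyan, A. Balitskiy, R. Karasev, and A. Sharipova, \emph{Elementary approach to closed billiard trajectories in asymmetric normed spaces}, Proc. Amer. Math. Soc. 144 (2016).

\bibitem{AKP} A. Akopyan, R. Karasev, and F. Petrov, \emph{Bang's problem and symplectic invariants}, J. Symplectic Geom. 17 (2019).

\bibitem{ABT} J. C. \'Alvarez Paiva, F. Balacheff, and K. Tzanev, \emph{Isosystolic inequalities for optical hypersurfaces}, Adv. Math. 301 (2016).

\bibitem{AKO} S. Artstein-Avidan, R. Karasev, and Y. Ostrover, \emph{From symplectic measurements to the Mahler conjecture}, Duke Math. J. 163 (2014).

\bibitem{AO} S. Artstein-Avidan and Y. Ostrover, \emph{Bounds for Minkowski billiard trajectories in convex bodies}, Int. Math. Res. Not. (2014).

\bibitem{AHN} G. Averkov, J. Hofscheier, and B. Nill, \emph{Generalized flatness constants, spanning lattice polytopes, and the Gromov width}, Manuscripta Math. 170 (2023).

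\bibitem{Balitskiy} A. Balitskiy, \emph{Equality cases in Viterbo's conjecture and isoperimetric billiard inequalities}, Int. Math. Res. Not. (2020).

\bibitem{BMP} A. Balitskiy, I. Mitrofanov, and A. Polyanskii, \emph{Triangle covering problems and the Viterbo inequality in the plane}, arXiv:2603.12495.

\bibitem{Duren} P. L. Duren, \emph{Univalent Functions}, Springer, 1983.

\bibitem{Eggleston} H. G. Eggleston, \emph{Note on a conjecture of L. A. Santal\'o}, Mathematika 8 (1961).

\bibitem{FTM} L. Fejes T\'oth and E. Makai, Jr., \emph{On the thinnest non-separable lattice of convex plates}, Studia Sci. Math. Hungar. 9 (1974).

\bibitem{GO} E. D. Gluskin and Y. Ostrover, \emph{Asymptotic equivalence of symplectic capacities}, Comment. Math. Helv. 91 (2016).

\bibitem{Gross} R. Gross, \emph{A conformal Skorokhod embedding}, Electron. Commun. Probab. 24 (2019).

\bibitem{Gruber} P. M. Gruber, \emph{Convex and Discrete Geometry}, Springer, 2007.

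\bibitem{HKO} P. Haim-Kislev and Y. Ostrover, \emph{A counterexample to Viterbo's conjecture}, arXiv:2405.16513.

\bibitem{HX} M. Henk and F. Xue, \emph{On successive minima-type inequalities for the polar of a convex body}, Rev. R. Acad. Cienc. Exactas F\'is. Nat. Ser. A Mat. 113 (2019).

\bibitem{Kuperberg} G. Kuperberg, \emph{From the Mahler conjecture to Gauss linking integrals}, Geom. Funct. Anal. 18 (2008).

\bibitem{LMS} J. Latschev, D. McDuff, and F. Schlenk, \emph{The Gromov width of $4$-dimensional tori}, Geom. Topol. 17 (2013).

\bibitem{Makai} E. Makai, Jr., \emph{On the thinnest non-separable lattice of convex bodies}, Studia Sci. Math. Hungar. 13 (1978).

\bibitem{MM} E. Makai, Jr. and H. Martini, \emph{Density estimates for $k$-impassable lattices of balls and general convex bodies in $\R^n$}, preprint, 2016.

\bibitem{MP} A. Mandini and M. Pabiniak, \emph{On the Gromov width of polygon spaces}, Transform. Groups 23 (2018).

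\bibitem{OpenAI} OpenAI, \emph{Symplectic balls in symmetric polar products}, preprint, September 2026, github.com/openai/math.

\bibitem{RS57} C. A. Rogers and G. C. Shephard, \emph{The difference body of a convex body}, Arch. Math. 8 (1957).

\bibitem{RS58} C. A. Rogers and G. C. Shephard, \emph{Convex bodies associated with a given convex body}, J. London Math. Soc. 33 (1958).

\bibitem{Rudolf} D. Rudolf, \emph{Viterbo's conjecture for Lagrangian products in $\R^4$ and symplectomorphisms to the Euclidean ball}, arXiv:2203.02294.

\bibitem{RudolfBilliard} D. Rudolf, \emph{The Minkowski billiard characterization of the EHZ-capacity of convex Lagrangian products}, J. Dynam. Differential Equations 36 (2024).

\bibitem{Schlenk} F. Schlenk, \emph{Embedding Problems in Symplectic Geometry}, de Gruyter, 2005.

\bibitem{Schneider} R. Schneider, \emph{Convex Bodies: The Brunn--Minkowski Theory}, 2nd ed., Cambridge University Press, 2014.

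\end{thebibliography}

\end{document}
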